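# Semidefinite relaxations obey the low-degree barrier: the price of tractability in linear inverse problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lower bound on the number of Gaussian measurements needed by every convex regularizer that has a semidefinite representation of a given size. The bound is unconditional, and it depends on the atomic set only through one moment of the overlap of two random atoms. For rank-one tensors of order $p$, the best regularizer of size $r$ needs $n^{p/2}/(\log r)^{p/2-1}$ measurements, up to powers of $\log n$, and theta bodies attain this rate. We also show that no semidefinite relaxation of the cut polytope of size $\exp(cn/\log^2 n)$ improves on the spectral bound for the Sherrington–Kirkpatrick model. The lower bounds follow from a general theorem that turns a low-degree likelihood bound into feasible points of every small semidefinite relaxation.

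## 1. Introduction

Let $a\in\mathbb R^N$ be an unknown unit vector from an atomic set, and let $\Phi$ be an $m\times N$ standard Gaussian matrix. Consider the program

$$\text{minimize } f(z)\quad\text{subject to}\quad \Phi z=\Phi a. \tag{P}$$

Chandrasekaran, Recht, Parrilo and Willsky [1] showed that the atomic norm is the natural choice of $f$. When it is intractable, as for tensors and cut matrices, they proposed semidefinite relaxations by theta bodies. They asked for a "systematic method to estimate the number of measurements required to recover points from polynomial-time computable norms". We give a lower bound that applies to all semidefinite representable regularizers at once, and show that it is nearly tight for their tensor example.

A convex set has **size at most $r$** if it is a linear image of $\mathcal L\cap\mathbb S^r_+$. Here $\mathbb S^r_+$ is the cone of positive semidefinite (PSD) $r\times r$ matrices and $\mathcal L$ is an affine subspace. A convex function $f:\mathbb R^N\to\mathbb R\cup\{+\infty\}$ has size at most $r$ if its epigraph does. We assume no symmetry and no bound on coefficients. Imposing a further linear matrix inequality of order $k$ increases the size by at most $k$.

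We say that (P) **succeeds** if it attains a finite minimum and every minimizer is within distance $1/2$ of $a$. This is weaker than exact recovery.

### 1.1 Previous results

*Particular regularizers.* For a given $f$, the number of measurements is the statistical dimension of a descent cone [1, 2]. Lower bounds are known for combinations of prescribed norms [3, 4]. For rank-one tensors of order $p$, a balanced unfolding needs $O(n^{\lceil p/2\rceil})$ measurements [4]. Experiments with theta bodies [5, 6] led Röhrich and Zhou to conjecture that $O(pn)$ suffice [6, Conjecture 3]. For the related completion problem of order three, Barak and Moitra [7] identified the scale $n^{3/2}$ for the sum-of-squares (SOS) hierarchy.

*The SOS hierarchy.* Pseudo-calibration [8] has given SOS lower bounds of degree $n^\epsilon$, for small $\epsilon$, for tensor PCA [9, 10] and the Sherrington–Kirkpatrick model [11]. These proofs analyze specific moment matrices and do not apply to other semidefinite programs.

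*General formulations.* Lee, Raghavendra and Steurer [12] proved that the exact cut polytope has size $2^{n^{\Omega(1)}}$, and proved superpolynomial bounds for approximating worst-case constraint satisfaction problems (CSPs). Average-case bounds are known for linear programs [13]. The title of a very recent preprint [14] announces exponential semidefinite lower bounds for CSPs. I have not been able to consult its text. I claim nothing here about CSPs, and I cannot exclude some overlap with it.

*Low-degree polynomials.* The low-degree likelihood ratio is the standard heuristic predictor of average-case hardness [15]. It does not rule out all efficient algorithms [16]. Its recently proved consequences concern particular tests, such as subgraph counts and eigenvalues [17, 18].

### 1.2 New results

**Theorem 1 (any atomic set).** There are absolute constants $c,C>0$ with the following property. Let $\mu$ be a probability measure on the unit sphere of $\mathbb R^N$, and put
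$$\kappa_q=\big(\mathbb E|\langle a,a'\rangle|^q\big)^{1/q},\qquad a,a'\sim\mu\text{ independent}.$$
Let $f$ have size at most $r$, and set $\ell=\log(r+N+16)$ and $q=C\ell\log^2\ell$. If $\kappa_q\le c$ and
$$m\le c\,\ell/\kappa_q,$$
then, for $a\sim\mu$ independent of $\Phi$, (P) succeeds with probability less than $1/2$.

**Theorem 2 (tensors).** Fix $p\ge3$, and let $a=u_1\otimes\dots\otimes u_p$ with independent uniform unit vectors $u_i\in\mathbb R^n$. Let $m^*(n,r)$ be the least $m$ for which some $f$ of size at most $r$ succeeds with probability at least $1/2$. For large $n$ and $n^{C_p}\le r\le\exp(n/\log^3n)$,
$$\frac{c_p}{(\log\log r)^{p}}\cdot\frac{n^{p/2}}{(\log r)^{p/2-1}}\ \le\ m^*(n,r)\ \le\ C_p(\log n)^{p/2}\cdot\frac{n^{p/2}}{(\log r)^{p/2-1}}.$$
Theta bodies attain the upper bound, with exact recovery.

So the relaxations proposed in [1] are optimal among all semidefinite regularizers, up to logarithms, from polynomial to nearly exponential size. The theta-body part of [6, Conjecture 3] is false at every fixed level.

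**Corollary 3 (sparse and low rank).** Let $\log^2n\le k\le n$, with $n$ large. A regularizer of size $n^{O(1)}$ that succeeds with probability at least $1/2$ for each $xx^T$, where $x\in\mathbb R^n$ is a $k$-sparse unit vector, needs $m\ge\min(k^2,n)/\log^2n$.

Up to logarithms, this is the better of the rates of the $\ell_1$ norm and the nuclear norm. The barrier found in [3] for combinations of norms thus holds for every polynomial-size regularizer.

**Theorem 4 (cut polytope).** For every $\eta>0$ there is $c>0$ such that the following holds for large $n$. Let $K\supseteq\{xx^T:x\in\{\pm1\}^n\}$ have size at most $\exp(cn/\log^2n)$. Let $W$ be a GOE matrix with off-diagonal variance $1/n$. Then, with probability at least $1-e^{-cn}$,
$$\sup_{X\in K}\langle W,X\rangle\ge(2-\eta)n.$$

The true maximum over cut matrices is about $1.526\,n$, and the top eigenvalue certifies $(2+o(1))n$. Theorem 4 proves, for all such relaxations, the hardness predicted in [19]. In particular, it raises the SOS degree bound of [11] from $n^\epsilon$ to $n/\log^3n$.

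The lower bounds rest on two general theorems. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^N$, with orthonormal Hermite polynomials $H_\alpha$. Write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|F\|^2=\mathbb E_\gamma|F|^2$. The noise operator
$$T_tF(x)=\mathbb E_{w\sim\gamma}F\big(e^{-t}x+\sqrt{1-e^{-2t}}\,w\big)$$
multiplies the degree-$n$ Hermite component $F^{=n}$ by $e^{-nt}$. Let $\Sigma_d$ be the cone of finite sums $\sum_iv_iv_i^T$, where the $v_i:\mathbb R^N\to\mathbb R^r$ are polynomials of degree at most $d$.

**Theorem 5 (noise turns positivity into sums of squares).** For every $t>0$ there are $c_t,C_t>0$ such that, for all $N$, $r$ and $d\ge2$, and every square-integrable $B:\mathbb R^N\to\mathbb S^r_+$,
$$\operatorname{dist}(T_tB,\Sigma_d)\le\delta_t(d)\,\|B\|,\qquad \delta_t(d)=C_t\exp(-c_t\,d/\log^2d).$$

The constants depend on neither $N$ nor $r$.

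A *planted model* consists of a finitely supported random parameter $\theta$ and probability measures $P_\theta$ on $\mathbb R^N$ with finite moments. With $\theta'$ an independent copy of $\theta$, put
$$L_\theta=\sum_{|\alpha|\le2d}(\mathbb E_{P_\theta}H_\alpha)H_\alpha,\qquad M^2=\mathbb E|\langle L_\theta,L_{\theta'}\rangle|.$$
Without the absolute value, $M$ would be the usual norm of the low-degree likelihood ratio. Thus $M\ge\|\mathbb E_\theta L_\theta\|\ge1$.

**Theorem 6 (pseudo-calibration works for every small relaxation).** Let $K$ have size at most $r$ and contain points $z_\theta$. There are $\bar z\in K$ and a continuous function $\varepsilon>0$ with $\|\varepsilon\|\le2(r+1)M\delta_t(d)$ such that, for every $g\in\mathbb R^N$,
$$\omega(g):=\mathbb E_\theta T_tL_\theta(g)+\varepsilon(g)>0,\qquad z(g):=\frac{\mathbb E_\theta[z_\theta\,T_tL_\theta(g)]+\varepsilon(g)\bar z}{\omega(g)}\in K.$$

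**Scope.** As in [1], the regularizer or relaxation is fixed before the random data are drawn. It may depend on the prior and on $m$. We prove nothing about general algorithms, and we do not know whether the factor $\log^2d$ in Theorem 5 is necessary.

## 2. Proof of Theorem 5

The idea of approximating PSD functions by low-degree squares comes from [12]. To reach exponentially small error, we take a square root of $B$ and split it according to its degree in the noise variables. The part of low degree in the noise is nearly a low-degree polynomial. The other parts give smaller PSD functions, to which we apply the same argument again.

### 2.1 Roots and splitting

A *root* is a square-integrable function $b$ whose values are operators $\mathcal H\to\mathbb R^r$, where $\mathcal H$ is a real separable Hilbert space. Put
$$\Gamma(b)=bb^*,\qquad \|b\|_4=\|\Gamma(b)\|^{1/2}.$$
This is the $L^4$ norm with values in the Schatten 4-class. By Hölder's inequality,
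$$\|\Gamma(b)-\Gamma(v)\|\le\|b-v\|_4(\|b\|_4+\|v\|_4).\tag{1}$$
The map $\Gamma$ is additive over direct sums of roots. If $v$ is a polynomial root of degree at most $d$, then $\Gamma(v)\in\Sigma_d$. We also use that $0\preceq A\preceq A'$ implies $\|A\|\le\|A'\|$.

For $s>0$, let $U_s^kb(x)$ be the degree-$k$ Hermite component of
$$w\mapsto b\big(e^{-s}x+\sqrt{1-e^{-2s}}\,w\big).$$
We regard $U_s^kb$ as a root with Hilbert space $L^2(\gamma;\mathcal H)$. Orthogonality in $w$ gives
$$T_s\Gamma(b)=\sum_{k\ge0}\Gamma(U_s^kb).\tag{2}$$
In particular, $T_s\Sigma_d\subseteq\Sigma_d$.

For $\rho^2+\sigma^2=1$, the Hermite addition formula reads
$$H_\alpha(\rho x+\sigma w)=\sum_{\beta\le\alpha}\binom\alpha\beta^{1/2}\rho^{|\alpha-\beta|}\sigma^{|\beta|}H_{\alpha-\beta}(x)H_\beta(w).$$
It shows that
$$U_s^k=(1+e^{-s})^{k/2}\,T_{s/2}U_{s/2}^k.\tag{3}$$
It also shows that $U_s^k$ maps degree $n$ to degree $n-k$ and multiplies squared norms by $\binom nk(1-e^{-2s})^ke^{-2s(n-k)}$.

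Fix times $s_1,\dots,s_j$. For a set $E$ of sequences $(k_1,\dots,k_j)$, define
$$U_Eb=\bigoplus_{(k_1,\dots,k_j)\in E}U_{s_j}^{k_j}\cdots U_{s_1}^{k_1}b.$$
Consider $n$ particles. At stage $i$, each remaining particle is lost independently with probability $1-e^{-2s_i}$. Let $K_i$ be the number lost at stage $i$, and let $\mathbb P_n$ be the law of $(K_1,\dots,K_j)$. The preceding description of $U_s^k$ gives
$$\|U_Eb\|^2=\sum_n\mathbb P_n(E)\,\|b^{=n}\|^2.\tag{4}$$

### 2.2 Two lemmas

Write $\mathcal E(F)=\sum_nn\|F^{=n}\|^2$.

**Lemma 7.** Every square-integrable PSD function $B$ has a root $b$ with $\Gamma(b)=B$ and the following properties, for all times and all $E$.

1. If $\mathbb P_n(E)\le\beta$ for all $n$, then $\|\Gamma(U_Eb)\|^2\le\frac32\beta\|B\|^2$.
2. If $\mathbb P_n(E)\le\beta n$ for all $n$, then $\|\Gamma(U_Eb)\|^2\le\frac92\beta\,\mathcal E(B)$.

*Proof.* For $u>0$ let $\varphi_u(y)=\sqrt3\,(1-u/y)_+$, with $\varphi_u(0)=0$. For $y>0$, integration over $u\in(0,\infty)$ gives
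$$\int\varphi_u(y)^2du=y,\qquad\int u\,\varphi_u(y)^2du=\frac{y^2}4,\qquad\int u\,\varphi_u'(y)^2du=\frac34.$$
Let $b_u=\varphi_u(B)$, and let $b=(b_u)_{u>0}$, with $\mathcal H=L^2(du;\mathbb R^r)$. Then $\Gamma(b)=B$, $\ b_u^2\preceq3I$, and $\int u\|b_u\|^2du=\|B\|^2/4$.

The third identity and Minkowski's inequality give
$$\int u\,|\varphi_u(y)-\varphi_u(y')|^2du\le\tfrac34|y-y'|^2.$$
The same bound holds for PSD matrices $Y,Y'$. Indeed, in terms of their eigenpairs $(y_i,e_i)$ and $(y'_j,e'_j)$,
$$|\varphi(Y)-\varphi(Y')|^2=\sum_{i,j}|\varphi(y_i)-\varphi(y_j')|^2\langle e_i,e_j'\rangle^2.$$
If $x,x_s$ are standard Gaussian vectors with correlation $e^{-s}$, then $\frac1{2s}\mathbb E|F(x)-F(x_s)|^2$ increases to $\mathcal E(F)$ as $s\downarrow0$. Hence $\int u\,\mathcal E(b_u)\,du\le\frac34\mathcal E(B)$.

Let $R_u=\Gamma(U_Eb_u)$. By (2), $0\preceq R_u\preceq3I$. Therefore
$$\|\Gamma(U_Eb)\|^2=2\iint_{u'<u}\mathbb E\operatorname{Tr}(R_uR_{u'})\,du'\,du\le6\int u\,\|U_Eb_u\|^2du.$$
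Both claims now follow from (4). ∎

**Lemma 8.** For every $s_0>0$ there are $c_0,C_0>0$, depending only on $s_0$, with the following property. For $s\ge s_0$, every $d$, and every root $b$ with $\|b\|_4<\infty$, some polynomial root $v$ of degree at most $d$ satisfies
$$\|T_sb-v\|_4\le C_0e^{-c_0d}\|b\|_4.$$

This is a matrix version of a known consequence of semigroup analyticity; compare [20].

*Proof.* The operators $T_s$ contract $\|\cdot\|_4$, so we may take $s=s_0$. By density we may assume that $b$ is a polynomial, and then that $\mathcal H$ is finite-dimensional. For complex $\zeta$, put $F(\zeta)=\sum_n\zeta^nb^{=n}$.

Fix $|\alpha|\le\pi/3$. For $u\ge0$, let $f=F(\exp(-ue^{i\alpha}))$ and $f_j=\partial f/\partial x_j$. Gaussian integration by parts gives
$$\frac d{du}\|f\|_4^4=-4\operatorname{Re}\Big(e^{i\alpha}\sum_j\mathbb E\big[\,|f^*f_j|^2+|f_jf^*|^2+\operatorname{Tr}(f_jf^*f_jf^*)\big]\Big).$$
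The modulus of the third term in brackets is at most each of the first two terms. So the bracket has argument in $[-\pi/6,\pi/6]$, and the derivative is nonpositive. Thus $\|F(e^{-z})\|_4\le\|b\|_4$ whenever $|\arg z|\le\pi/3$.

These points $e^{-z}$, together with $0$, cover an open rectangle $\Omega$ containing $[0,e^{-s_0}]$. Let $\psi$ be a conformal map from the unit disc onto $\Omega$ with $\psi(0)=0$, and let $\psi(w_0)=e^{-s_0}$. Expand $F(\psi(w))=\sum_kv_kw^k$. Since $\psi(0)=0$, each $v_k$ is a polynomial of degree at most $k$. Cauchy's estimate gives $\|v_k\|_4\le\|b\|_4$.

Take $v$ to be the entrywise real part of $\sum_{k\le d}v_kw_0^k$. The error is at most $|w_0|^{d+1}(1-|w_0|)^{-1}\|b\|_4$. ∎

### 2.3 The recursion

Fix $d$ and define
$$\Delta(s)=\sup\{\operatorname{dist}(T_sB_0,\Sigma_d):B_0\succeq0,\ \|B_0\|\le1\}.$$
This function is nonincreasing and at most $1$. So we may assume that $t=2\tau$ with $\tau\le1/2$, and that $d$ is large in terms of $\tau$.

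**Parameters.** Take $c_0,C_0$ from Lemma 8 with $s_0=\tau/8$, and put $\Lambda=c_0d$. Let $J\ge2$ be the largest integer with $400\cdot2^JJ^2\le\tau\Lambda$, and put $h=\tau2^{-J}$. Then
$$\Lambda h\ge400J^2,\qquad 2^J\ge c_\tau\,d/\log^2d.$$
For $1\le j\le J$ put
$$p_j=2^{j-1}h,\qquad\Lambda_j=(1+1/J)^{j-1}\Lambda\in[\Lambda,3\Lambda].$$
Define $t_0=0$, define $t_j$ by $1-e^{-2t_j}=p_1+\dots+p_j$, and let $s_j=t_j-t_{j-1}$. Each of the original particles is then lost at stage $j$ with probability $p_j$. Since $\sum p_j<1/2$, the derivative of $1-e^{-2s}$ lies in $[1,2]$ on $[0,t_J]$. Hence
$$h+t_j\le2^jh,\qquad s_J\ge p_J/2=\tau/4.$$

**A sequential test.** Say that stage $j$ *fails* if $K_j>\Lambda_jp_j$. Let $E_j$ be the event, depending on the first $j$ stages, that $j$ is the first failure. Let $E_*$ be the event that no stage fails. Markov's inequality gives $\mathbb P_n(E_1)\le n/\Lambda$.

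A late first failure is unlikely for every $n$. To see this, let $j\ge2$ and $y=1/(8J)$. Since $p_j=2p_{j-1}$,
$$\mathbb E_n\big[(1+y)^{K_j}(1-2y)^{K_{j-1}}\big]=(1+yp_j-2yp_{j-1})^n=1.$$
On $E_j$, the logarithm of the variable in brackets is at least
$$\Lambda_{j-1}p_j\big[(1+8y)\log(1+y)+\tfrac12\log(1-2y)\big]\ \ge\ \Lambda_{j-1}p_j\,y\Big[\frac{1+8y}{1+y}-\frac1{1-2y}\Big].$$
The last bracket is at least $5y-16y^2\ge3y$, and $3y^2\Lambda p_j\ge8\cdot2^j$. Therefore
$$\mathbb P_n(E_j)\le\exp(-8\cdot2^j)\qquad\text{for all }n\text{ and all }j\ge2.$$

**The decomposition.** Let $B_0\succeq0$ with $\|B_0\|\le1$, and put $B=T_hB_0$. Then $\|B\|\le1$ and $\mathcal E(B)\le\sup_nne^{-2nh}\le1/(2eh)$. Take the root $b$ of Lemma 7, and put $R_j=\Gamma(U_{E_j}b)$ and $R_*=\Gamma(U_{E_*}b)$. Applying (2) at each stage gives
$$T_{t_J}B=R_*+\sum_{j=1}^JT_{t_J-t_j}R_j.\tag{5}$$
Each $R_j$ is PSD. By Lemma 7, $\|R_j\|\le a_j$, where $a_1=1/20$ and $a_j=2\exp(-4\cdot2^j)$ for $j\ge2$. These numbers satisfy
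$$\sum_ja_je^{2^j}\le\tfrac12.\tag{6}$$

**The term $R_*$.** Let $b'$ be the root obtained from $b$ by requiring that stages $1,\dots,J-1$ do not fail. By (2), $\|b'\|_4\le1$ and $\|U_{E_*}b\|_4\le1$. By (3),
$$U_{E_*}b=T_{s_J/2}\,b'',\qquad b''=\bigoplus_{k\le\Lambda_Jp_J}(1+e^{-s_J})^{k/2}U^k_{s_J/2}b'.$$
Since $\Lambda_Jp_J\le\Lambda$, identity (2) gives $\Gamma(b'')\preceq2^\Lambda T_{s_J/2}\Gamma(b')$. Hence $\|b''\|_4\le2^{\Lambda/2}\le e^{c_0d/2}$. Lemma 8 and (1) now give, for large $d$,
$$\operatorname{dist}(R_*,\Sigma_d)\le\epsilon_0:=3C_0e^{-c_0d/2}.$$

**Conclusion.** Distance to a convex cone is sublinear. Applying $T_{s-h-t_J}$ to (5) therefore gives
$$\Delta(s)\le\epsilon_0+\sum_{j=1}^Ja_j\,\Delta(s-2^jh)\qquad(s\ge\tau).$$
We claim that $\Delta(ih)\le2\epsilon_0+e^{2^J-i}$ for every integer $i\ge0$. This is trivial for $i\le2^J$. For larger $i$ it follows by induction from the recursion and (6). Taking $i=2^{J+1}$ gives $\Delta(t)\le2\epsilon_0+e^{-2^J}$, which proves Theorem 5. ∎

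## 3. Proof of Theorem 6

Write $K=\pi(\mathcal L\cap\mathbb S^r_+)$. Choose $X_\theta\in\mathcal L\cap\mathbb S^r_+$ with $\pi(X_\theta)=z_\theta$, and put $A_\theta=X_\theta\oplus1$.

We first rescale, in the spirit of [21]. Work on the sum of the ranges of the $A_\theta$. Let $\bar A$ maximize the determinant on that subspace over the convex hull of the $A_\theta$, and let $\bar z\in K$ be the corresponding convex combination of the $z_\theta$. First-order optimality gives $\operatorname{Tr}(\bar A^{-1}A_\theta)\le r+1$. So the PSD matrices $\hat A_\theta=\bar A^{-1/2}A_\theta\bar A^{-1/2}$ satisfy $|\hat A_\theta|\le r+1$.

Put $Z=\mathbb E_\theta[\hat A_\theta L_\theta]$. Then
$$\|Z\|^2=\mathbb E\big[\operatorname{Tr}(\hat A_\theta\hat A_{\theta'})\langle L_\theta,L_{\theta'}\rangle\big]\le(r+1)^2M^2.$$
For a polynomial vector $v$ of degree at most $d$, the definition of $L_\theta$ gives
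$$\langle Z,vv^T\rangle=\mathbb E_\theta\,\mathbb E_{P_\theta}[v^T\hat A_\theta v]\ge0.$$
So $Z$ is nonnegative on $\Sigma_d$. Let $Y(g)\succeq0$ be the negative part of the matrix $T_tZ(g)$. By Theorem 5,
$$\|Y\|^2=-\langle T_tZ,Y\rangle=-\langle Z,T_tY\rangle\le\|Z\|\operatorname{dist}(T_tY,\Sigma_d)\le\delta_t(d)\|Z\|\|Y\|.$$
Thus $\|Y\|\le\epsilon_1:=(r+1)M\delta_t(d)$.

Put $\varepsilon(g)=|Y(g)|+\epsilon_1$. Then
$$\mathbb E_\theta[A_\theta T_tL_\theta(g)]+\varepsilon(g)\bar A=\bar A^{1/2}\big(T_tZ(g)+\varepsilon(g)I\big)\bar A^{1/2}\succeq\epsilon_1\bar A.$$
The last diagonal entry of the left side is $\omega(g)$, so $\omega(g)\ge\epsilon_1>0$. Dividing by $\omega(g)$ gives a PSD affine combination of the $A_\theta$. Its upper block lies in $\mathcal L\cap\mathbb S^r_+$, and $\pi$ maps this block to $z(g)$. ∎

## 4. Lower bounds on the number of measurements

Let $h_K(g)=\sup_{z\in K}\langle g,z\rangle$, and let $w(K)=\mathbb E_\gamma h_K$ be the Gaussian width. We use the notation of Theorem 1 and put $\kappa=\kappa_q$ and $\lambda=\sqrt{\ell/\kappa}$. Note that $\kappa\ge\kappa_2=|\mathbb E\,aa^T|>0$.

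**Proposition 9.** Let $K$ lie in the ball of radius $2$ and have size at most $r+N+2$. Suppose that $\kappa\le2^{-14}$ and
$$\mu\{a:\langle z,a\rangle\ge1/2\text{ for some }z\in K\}\ge1/8.$$
Then $w(K)\ge\lambda/16$.

*Proof.* Take $t=\log2$ and $d=\lfloor q/2\rfloor$. If the constant $C$ in the definition of $q$ is large enough, then $q\ge7$ and $2e^{2\ell}\delta_t(d)\le1$.

Conditioning $\mu$ on the displayed set multiplies $\mathbb E|\langle a,a'\rangle|^q$ by at most $64$. Passing to the empirical measure of a suitable large sample, we obtain a finitely supported prior on that set with
$$\mathbb E|\langle a,a'\rangle|^q\le128\kappa^q\le(2\kappa)^q.$$
For each $a$ in its support, choose $z_a\in K$ with $\langle z_a,a\rangle\ge1/2$, and let $P_a=\mathcal N(\lambda a,I)$. Since $\mathbb E_{P_a}H_\alpha=(\lambda a)^\alpha/\sqrt{\alpha!}$,
$$\langle L_a,L_{a'}\rangle=\sum_{k\le2d}\frac{\lambda^{2k}\langle a,a'\rangle^k}{k!},\qquad M^2\le e^{2\lambda^2\kappa}=e^{2\ell}.$$

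Apply Theorem 6. It gives $\|\varepsilon\|\le1$, so $\mathbb E\omega\le2$ and $\|\omega\|\le2e^\ell$. Since $\mathbb E_\gamma[g\,T_tL_a(g)]=\lambda a/2$,
$$\mathbb E[\omega h_K]\ge\mathbb E[\omega(g)\langle g,z(g)\rangle]=\tfrac\lambda2\,\mathbb E\langle z_a,a\rangle+\mathbb E[\varepsilon(g)\langle g,\bar z\rangle]\ge\tfrac\lambda4-2.$$
The function $h_K$ is 2-Lipschitz. With $w=w(K)\ge0$, Gaussian concentration gives
$$\|(h_K-w-4\sqrt\ell)_+\|^2\le\int_0^\infty2s\,e^{-(4\sqrt\ell+s)^2/8}\,ds\le8e^{-2\ell}.$$
As $\omega>0$, Cauchy–Schwarz gives $\mathbb E[\omega h_K]\le2w+8\sqrt\ell+6$. Hence $2w\ge\lambda/4-16\sqrt\ell\ge\lambda/8$. ∎

We also use the two-sided Chevet inequality [22, Theorem 11.2.4]. For a set $K$ in the ball of radius $2$, it states that
$$\mathbb E\sup_{|y|=1}\big|h_K(\Phi^Ty)-w(K)\big|\le C'\sqrt m,\tag{7}$$
where $C'$ is an absolute constant.

**Proof of Theorem 1.** Take $c\le2^{-14}$, and suppose that the success event $S$ has probability at least $1/2$. Let $v$ be the optimal value of (P), and let $v_*$ be a median of $v$ conditional on $S$. Then $S\cap\{v\le v_*\}$ and $S\cap\{v\ge v_*\}$ each have probability at least $1/4$. Put
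$$K_0=\{z:f(z)\le v_*,\ |z|\le2\},\qquad A=\{a':\langle z,a'\rangle\ge1/2\text{ for some }z\in K_0\}.$$
The first event shows that $\mu(A)\ge1/4$. Choose a witness $z_{a'}\in K_0$ for each $a'\in A$. These sets are semialgebraic, so the choice can be made measurably.

For $|z|\le2$ we have $\mathbb E\langle z,a\rangle^2\le4\kappa_2\le4\kappa$, so $\mathbb P(\langle z,a\rangle>1/4)\le64\kappa$. Call $a$ *typical* if
$$\mu\{a'\in A:\langle z_{a'},a\rangle>1/4\}\le1/8.$$
By Markov's inequality, $a$ is atypical with probability at most $512\kappa\le1/32$. For typical $a$, Proposition 9 applies to
$$K_a=K_0\cap\{z:\langle z,a\rangle\le1/4\}$$
and gives $w(K_a)\ge\lambda/16$.

Fix a typical $a$. We have $\mathbb E|\Phi a|\le\sqrt m$ and $m\le c\lambda^2$. If $c$ is small, (7) and Markov's inequality show that, with probability at least $7/8$,
$$h_{K_a}(\Phi^Ty)>\langle y,\Phi a\rangle\qquad\text{for all unit }y.$$
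Then no hyperplane separates $\Phi a$ from the convex set $\Phi K_a$, so $\Phi a\in\Phi K_a$.

Thus $K_a$ contains a feasible point $z$ of (P), except with probability at most $1/32+1/8<1/4$. This must happen at some outcome in $S\cap\{v\ge v_*\}$. There $f(z)\le v_*\le v$, so $z$ is a minimizer. But $|z-a|\ge3/4$, which contradicts success. ∎

**Lower bound in Theorem 2.** Independent uniform unit vectors in $\mathbb R^n$ satisfy $(\mathbb E|\langle u,u'\rangle|^q)^{1/q}\le\sqrt{q/n}$. So $\kappa_q\le(q/n)^{p/2}$. In the stated range, $\ell\asymp\log r$ and $q=o(n)$. Theorem 1 gives $m^*\ge c\,\ell\,(n/q)^{p/2}$, which is the claimed bound. ∎

**Proof of Corollary 3.** Take $k$ disjoint blocks of $\lfloor n/k\rfloor$ coordinates. Let $x$ have one entry $\pm k^{-1/2}$ in each block, with independent uniform signs and positions. Then $k\langle x,x'\rangle$ is a sum of $k$ independent centered variables, each bounded by $1$ and of variance at most $2k/n$. For the atoms $xx^T$, Bernstein's inequality gives $\kappa_q=O(q/n+q^2/k^2)$. Apply Theorem 1, with $\ell\asymp\log n$ and $q=O(\log n\,(\log\log n)^2)=o(k)$. ∎

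## 5. Theta bodies attain the bound

In this section constants depend on $p$. Let $\mathcal I$ be the ideal generated by the polynomials $|u_i|^2-1$. Consider linear functionals $\tilde{\mathbb E}$ on polynomials of degree at most $2k$ that vanish on $\mathcal I$, are nonnegative on squares, and satisfy $\tilde{\mathbb E}1=1$. Let $\Theta_k$ be the set of all $\tilde{\mathbb E}[u_1\otimes\dots\otimes u_p]$.

Up to a constant factor in the level $k$, these are the theta bodies of [1, §4.2]. Dropping the normalization $\tilde{\mathbb E}1=1$ describes the epigraph of the gauge of $\Theta_k$, so this gauge has size at most $(pn+1)^k$.

**Proposition 10.** For $1\le D\le n$ there is $k=O(D)$ with the following property. If $f$ is the gauge of $\Theta_k$ and $m\ge Cn(n/D)^{p/2-1}\log n$, then each fixed unit rank-one tensor is the unique minimizer of (P) with probability at least $1-e^{-n}$.

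Taking $D=\lfloor c\log r/\log n\rfloor$ completes the proof of Theorem 2. The spectral certificates below follow the symmetrization method of [23, 24, 25]. For exact recovery we need them to vanish at the atom.

By orthogonal invariance, take $a=e_1^{\otimes p}$. Write
$$u_i=(\alpha_i,\sqrt p\,y_i),\qquad y=(y_1,\dots,y_p),\qquad s=|y|^2,$$
with $\alpha_i\in\mathbb R$ and $y_i\in\mathbb R^{n-1}$. Write $F\preccurlyeq G$ if $G-F$ is, modulo $\mathcal I$, a sum of squares of polynomials of degree $O(D)$.

We have $0\preccurlyeq s\preccurlyeq1$. Any product $\beta$ of distinct $\alpha_i$ satisfies $\beta^2\preccurlyeq1$ and $\pm\beta\preccurlyeq1$. Also $\alpha_1\cdots\alpha_p\preccurlyeq(1+\alpha_i^2)/2$ for each $i$. Averaging over $i$ gives
$$s\preccurlyeq2(1-\alpha_1\cdots\alpha_p).\tag{8}$$

**Lemma 11.** Let $G$ be a multilinear form in $\nu\ge2$ of the blocks $y_i$, with independent standard Gaussian coefficients. Then $\pm G\preccurlyeq\xi s$ for a random $\xi\ge0$ with $\mathbb E\xi^2\le Cn(n/D)^{\nu/2-1}\log n$.

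*Proof.* Put $b=\lfloor\nu/2\rfloor$.

*Step 1: operators.* Let $\mathcal P_j$ be the space of homogeneous polynomials of degree $j$ in variables $\zeta$ indexed like $y$. Give it the Fischer inner product, in which $\partial_i$ is adjoint to multiplication by $\zeta_i$. For multi-indices with $|\sigma|=|\rho|=k$, the vector $e_y=\langle y,\zeta\rangle^j/\sqrt{j!}$ satisfies
$$\langle e_y,\zeta^\sigma\partial^\rho e_y\rangle=(j)_k\,y^{\sigma+\rho}s^{j-k},$$
where $(j)_k$ is the falling factorial.

Write a Gaussian multilinear form in $2b$ blocks as $F=\sum g_{\sigma\rho}y^\sigma y^\rho$, where $\sigma$ uses the first $b$ blocks and $\rho$ the other $b$. On $\mathcal P_j$, put $A_{\sigma\rho}=\zeta^\sigma\partial^\rho$ and $Y=\sum g_{\sigma\rho}A_{\sigma\rho}$. The multiplications and derivatives use disjoint variables, so
$$\langle e_y,Ye_y\rangle=(j)_b\,Fs^{j-b},\qquad\langle e_y,Y^2e_y\rangle=(j)_{2b}\,F^2s^{j-2b}.\tag{9}$$
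By Euler's identity in each block, $\sum A_{\sigma\rho}A_{\sigma\rho}^*$ and $\sum A_{\sigma\rho}^*A_{\sigma\rho}$ both have norm at most $V=j^b(j+n)^b$.

*Step 2: norms.* Expand an expected product of $2k$ factors $Y$ or $Y^*$ by Wick's formula. Each pairing contributes an operator of norm at most $V^k$, as in [26]. Indeed, it is a product of $k$ block columns and $k$ block rows, tensored with identities, each of norm at most $\sqrt V$.

Let $L=\lceil j\log(pn)\rceil\ge\log\dim\mathcal P_j$. Let $Z=\sum_{l=1}^{n-1}(Y_l^2-\mathbb EY_l^2)$, where the $Y_l$ are independent copies of $Y$. The expansion of $\mathbb E\operatorname{Tr}(YY^*)^L$ has $(2L-1)!!$ terms. The expansion of $\mathbb E\operatorname{Tr}(ZZ^*)^L$ has as many terms as its scalar analogue, namely $\mathbb E(\chi^2_{n-1}-n+1)^{2L}$. Therefore
$$(\mathbb E\|Y\|_{\rm op}^{2L})^{1/2L}\le C\sqrt{LV},\qquad(\mathbb E\|Z\|_{\rm op}^{2L})^{1/2L}\le CV(\sqrt{nL}+L).$$
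Let $X$ be the largest ratio of one of these operator norms to its bound, over $1\le j\le D+2b$. There are $O(n)$ ratios and each has $L\ge\log n$, so $\mathbb EX^2\le C$.

If $\nu=2b$, apply (9) with $j=i+b$. For $0\le i\le D$ it gives
$$\pm Gs^i\preccurlyeq CX\sqrt{n\log n}\,\Big(\frac n{i+1}\Big)^{(b-1)/2}s^{i+b}.\tag{10}$$
If $\nu=2b+1$, write $G=\sum_lx_lF_l$, where $x$ is the last block, and put $Q=\sum_l(F_l^2-\mathbb EF_l^2)$. Then (9) with $j=i+2b$ gives
$$Qs^i\preccurlyeq CX\,n\log n\,\Big(\frac n{i+1}\Big)^{b-1/2}s^{i+2b}.\tag{11}$$

*Step 3: removing the multiplier.* Both (10) and (11) have the form
$$Rs^i\preccurlyeq\vartheta\,(i+1)^{-\eta}s^{i+k},\qquad k\ge\eta+1,\quad\eta\ge0.$$
Multiply by $\binom Di(1-s)^{D-i}$ and sum over $i$. This gives $R\preccurlyeq\vartheta P(s)$ for the polynomial $P(s)=s^k\,\mathbb E(I+1)^{-\eta}$, where $I\sim\mathrm{Bin}(D,s)$.

For $0<s\le1$ we have $\mathbb E[((I+1)\cdots(I+k))^{-1}]\le(Ds)^{-k}$. By Jensen's inequality, $\mathbb E(I+1)^{-\eta}\le C(Ds)^{-\eta}$. So $P(s)\le CD^{-\eta}s$ on $[0,1]$. By the Markov–Lukács theorem, the difference is a combination of $1$, $s$, $1-s$ and $s(1-s)$ with sum-of-squares coefficients of degree $O(D)$. Hence $R\preccurlyeq C\vartheta D^{-\eta}s$.

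This proves the even case. In the odd case $\sum_l\mathbb EF_l^2\preccurlyeq ns$, so
$$\sum_lF_l^2\preccurlyeq\xi^2s,\qquad\xi^2=n+CXn(n/D)^{b-1/2}\log n.$$
Finally, $\pm G\preccurlyeq\frac\xi2|x|^2+\frac1{2\xi}\sum_lF_l^2\preccurlyeq\xi s$. ∎

**Proof of Proposition 10.** Split a standard Gaussian tensor as $g=g_0+g_1$, where $g_0$ keeps the entries with at most one index different from $1$. Then $\mathbb E|g_0|^2\le pn$.

The polynomial $\langle g_1,u_1\otimes\dots\otimes u_p\rangle$ is a sum of at most $2^p$ constant multiples of terms $\beta G$. Here $\beta$ is a product of distinct $\alpha_i$, and $G$ is as in Lemma 11. Each term satisfies
$$\beta G=\tfrac{1+\beta}2\,G+\tfrac{1-\beta}2\,(-G)\preccurlyeq\xi s.$$
By (8), there is a random $\Xi$ with $\mathbb E\,\Xi^2\le Cn(n/D)^{p/2-1}\log n$ such that
$$\langle g_1,z\rangle\le\Xi\,(1-\langle a,z\rangle)\qquad\text{for all }z\in\Theta_k.$$
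So $g_1+\Xi a$ lies in the normal cone at $a$. The expected squared distance from $g$ to this cone is at most $2pn+2\,\mathbb E\,\Xi^2$.

By [1, Proposition 3.6], this quantity bounds $w^2$, where $w$ is the Gaussian width of the spherical part of the tangent cone. By [1, Corollary 3.3], if $m\ge w^2+1$ then exact recovery fails with probability at most $\exp(-\frac12(m/\sqrt{m+1}-w)^2)$. The proposition follows. ∎

## 6. Proof of Theorem 4

Intersect $K$ with the elliptope $\{X\succeq0:X_{ii}=1\}$. This adds at most $n$ to the size and can only decrease the supremum. Fix a small $\alpha\in(0,1)$, and put
$$m=\lfloor(1-\alpha)n\rfloor,\qquad d=\lfloor\alpha n/4\rfloor,\qquad t=\alpha^3/30.$$

We use the quiet planting of [19]. The Gaussian variable is $g=(y_1,\dots,y_m)\in(\mathbb R^n)^m$. The parameter $x$ is uniform on $\{\pm1\}^n$, and $z_x=xx^T$. Under $P_x$, the $y_i$ are independent with law $\mathcal N(0,I-xx^T/n)$.

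**The low-degree bound.** For one sample, the degree-$k$ part of $L_x$ is $H_k(0)H_k(\langle y,x\rangle/\sqrt n)$. Put $R=\langle x,x'\rangle/n$. Since $\sum_kH_k(0)^2R^k=(1-R^2)^{-1/2}$ as power series, taking the product over the samples gives
$$\langle L_x,L_{x'}\rangle=\sum_{k\le d}\frac{m(m+2)\cdots(m+2k-2)}{2^kk!}\,R^{2k}\ge0.$$
As $\mathbb ER^{2k}\le2^kk!/n^k$, we obtain
$$M^2\le\sum_{k\ge0}\Big(\frac{m+2d}n\Big)^k\le\frac2\alpha.$$
For small $c$ and large $n$, Theorem 6 therefore gives $\|\varepsilon\|\le t/2$. Also $\mathbb E\omega\ge1$ and $\|\omega\|\le2M$.

**A feasible point nearly orthogonal to the samples.** Let $Q=\frac1n\sum_iy_iy_i^T$. Under $P_x$ we have $x^TQx=0$, so
$$\mathbb E_\gamma[T_tL_x\cdot x^TQx]=m(1-e^{-2t})\le2tn.$$
Since $\bar z$ is PSD with trace $n$, we have $\|\langle Q,\bar z\rangle\|\le\sqrt3\,n$. Hence $\mathbb E[\omega\,\langle Q,z(g)\rangle]\le3tn$, and the integrand is nonnegative.

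The event $E=\{\langle Q,z(g)\rangle\le6tn\}$ thus satisfies $\mathbb E[\omega1_E]\ge1/2$. By Cauchy–Schwarz,
$$\gamma(E)\ge\frac1{16M^2}\ge\frac\alpha{32}.$$

Let $\Pi$ be the projection onto the span of the $y_i$. The least nonzero eigenvalue of $Q$ converges in probability to $(1-\sqrt{1-\alpha})^2\ge\alpha^2/4$. So $\Pi\preceq5\alpha^{-2}Q$ with probability $1-o(1)$. Thus, with probability at least $\alpha/32-o(1)$, some $X\in K$ satisfies $\langle\Pi,X\rangle\le\alpha n$.

**Coupling with $W$.** The range of $\Pi$ is a uniform $m$-dimensional subspace. We may therefore couple $\Pi$ to be the projection onto the eigenvectors of $W$ with eigenvalues $\lambda_1\le\dots\le\lambda_m$, the $m$ lowest. Then
$$W\succeq\lambda_{m+1}I-(\lambda_{m+1}-\lambda_1)\Pi.$$
By the semicircle law, we can choose $\alpha\le\eta/20$ so that $\lambda_{m+1}\ge2-\eta/4$ with probability $1-o(1)$. Also $\lambda_n-\lambda_1\le5$ with probability $1-o(1)$. Since $X$ is PSD with trace $n$,
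$$\mathbb P\big(h_K(W)\ge(2-\eta/2)n\big)\ge\alpha/32-o(1).$$
Finally, $|X|\le n$ on $K$, so $h_K(W)$ is a $\sqrt{2n}$-Lipschitz function of independent standard Gaussians. Gaussian concentration gives $h_K(W)\ge(2-\eta)n$ with probability at least $1-e^{-cn}$. ∎
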